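\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\pr}{\mathbb P}
\newcommand{\ex}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\whp}{\emph{whp}}

\title{Regular induced subgraphs of superlogarithmic order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ramsey's theorem shows that every graph on $n$ vertices has a regular induced subgraph on $\Omega(\log n)$ vertices. Erd\H{o}s, Fajtlowicz and Staton conjectured that this can be improved to $\omega(\log n)$. We prove their conjecture.
\end{abstract}

\section{Introduction}

Let $f(n)$ be the largest integer such that every graph on $n$ vertices has a regular induced subgraph on at least $f(n)$ vertices. Cliques and independent sets are regular, so $f(n)=\Omega(\log n)$ by Ramsey's theorem. Erd\H{o}s, Fajtlowicz and Staton (see \cite{Er,CG}) conjectured that $f(n)/\log n\to\infty$.

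Most of the work on this problem concerns upper bounds. Bollob\'as (see \cite{CG}) showed that $f(n)\le n^{1/2+o(1)}$. This was sharpened by Alon, Krivelevich and Sudakov \cite{AKS}, and Dyson and McKay \cite{DM} recently obtained $f(n)=O(\sqrt n)$. The lower bound has improved only by a constant factor, through better estimates for Ramsey numbers \cite{CGMS}. Even the weaker question of whether $f(n)-t(n)\to\infty$, where $t(n)$ is the guaranteed order of a clique or independent set, is listed as open in \cite{DM}. An approach to the conjecture through congruences of degrees is explored in \cite{RHQ}. We settle both questions.

\begin{theorem}\label{main}
For every $K>0$ and all sufficiently large $n$, every graph on $n$ vertices has a regular induced subgraph on at least $K\log n$ vertices. That is, $f(n)/\log n\to\infty$.
\end{theorem}

The theorem is really about Ramsey graphs, that is, graphs with no clique or independent set of order $K\log n$. For the standard example $G(n,1/2)$, Krivelevich, Sudakov and Wormald \cite{KSW} showed that the largest regular induced subgraph has about $n^{2/3}$ vertices. Their second moment argument depends on the independence of the edges. In an arbitrary Ramsey graph one can prescribe the adjacencies of a vertex only to a small multiple of $\log n$ other vertices.

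We work with tuples in place of single vertices. There are $n^t$ tuples of length $t$, but the degrees from a set $X$ of $K\log n$ vertices into such a tuple can take only $n^{K\log(t+1)}$ values. For large constant $t$, one can therefore exchange a tuple for another so as to change the degree of just one vertex of $X$. The possible changes are limited by divisibility. Using the polynomial Freiman--Ruzsa theorem \cite{GGMT}, we show that parity is the only obstruction. It does occur, for instance in the graph defined by the inner product on $\mathbb F_2^r$. Where it occurs, however, the graph has large pieces of low rank over $\mathbb F_2$, and we use these to get the parities right in advance.

Section 2 collects notation and tools. Section 3 states a key lemma on correcting degrees and deduces Theorem \ref{main} from it. The key lemma is proved in Section 4, and Section 5 has some closing remarks.

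\section{Notation and tools}

Logarithms are natural. For positive constants, $a\ll b$ means that $a$ is sufficiently small in terms of $b$ and of all constants chosen earlier. We take $n$ large in terms of all constants, and \whp\ means with probability tending to $1$. A random member of a set is uniform unless stated otherwise. We write $A(u,v)\in\{0,1\}$ for adjacency, and $d(v,S)$ for the number of neighbours of $v$ in a set or tuple $S$.

We use four known results. The first is due to Kwan, Sah, Sauermann and Sawhney.

\begin{theorem}[{\cite[Section 4]{KSSS}}]\label{rich}
For every $K$ there is $\rho_0>0$ such that the following holds for large $N$. Every graph on $N$ vertices with no clique or independent set of order at least $K\log N$ has an induced subgraph on $n\ge\sqrt N$ vertices in which, for every set $Y$ of at least $N^{-\rho_0/2}n$ vertices, all but at most $n^{1/3}$ vertices $v$ satisfy $\rho_0|Y|\le d(v,Y)\le(1-\rho_0)|Y|$.
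\end{theorem}

\begin{theorem}[{\cite[Lemma 5.2]{CF}}]\label{reg}
For every $\eps>0$ there is $c_\eps>0$ such that every graph on $N$ vertices has a set $Y$ of at least $c_\eps N$ vertices for which the pair $(Y,Y)$ is $\eps$-regular.
\end{theorem}

\begin{theorem}[\cite{GGMT}]\label{pfr}
If $S$ is a finite subset of an abelian group of exponent dividing $q$, and $|S+S|\le D|S|$, then $S$ is covered by $(2D)^{O(q^3)}$ cosets of a subgroup of order at most $|S|$.
\end{theorem}

\begin{theorem}[\cite{Kl}]\label{kleit}
A family of subsets of $[N]$ whose pairwise symmetric differences have size at most $2j<N$ has at most $\sum_{i\le j}\binom Ni$ members.
\end{theorem}

A probability measure with atoms at most $1/j$ is a mixture of uniform measures on $j$-sets. So by Markov's inequality, the subgraph $G=(V,E)$ given by Theorem \ref{rich} has the following property for some constants $c,\rho\in(0,1/10]$. We say that $v$ \emph{splits} $\mu$ if $\rho\le\mu(N(v))\le1-\rho$.

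\begin{itemize}
\item[(R)] Every probability measure on $V$ with atoms at most $n^{c-1}$ is split by all but at most $\sqrt n$ vertices.
\end{itemize}

From now on $G$ is an $n$-vertex graph with property (R), $K\ge1$ is an arbitrary constant, and $k=\lfloor K\log n\rfloor$. To prove Theorem \ref{main} it suffices to find a regular induced subgraph of $G$ on at least $k/2$ vertices. Put $\alpha=c/200$, and call a set of vertices \emph{large} if it has size at least $n^{1-\alpha}$.

Our first lemma is a greedy embedding in the manner of Pr\"omel and R\"odl \cite{PR}.

\begin{lemma}\label{embed}
Let $\Gamma$ be a graph on $[s]$, where $\rho^s\ge n^{-\alpha}$. Let $Y_1,\dots,Y_s$ and $U_1,\dots,U_j$ be large sets, where $j\le n^{1/10}$. Then there are vertices $v_i\in Y_i$ inducing $\Gamma$ such that, in each $U_l$, every possible neighbourhood in $\{v_1,\dots,v_s\}$ occurs at least $\rho^s|U_l|$ times.
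\end{lemma}

\begin{proof}
Choose the $v_i$ in turn. The vertices already chosen cut the given sets into at most $(j+s)2^s$ pieces, each of size at least $n^{1-2\alpha}$. By (R), the appropriate piece of $Y_i$ contains a new vertex that splits all of them.
\end{proof}

A family $\cF$ of $t$-tuples is \emph{$\beta$-spread} if, for every $I\subseteq[t]$, the restriction $T_I$ of a random $T\in\cF$ takes each value with probability at most $n^{-(1-\beta)|I|}$. A subfamily of relative size at least $n^{-2\alpha}$ in a $2\alpha$-spread family is $4\alpha$-spread. The next lemma is the density-restoring partition of G\"o\"os, Pitassi and Watson \cite{GPW}.

\begin{lemma}\label{cells}
Let $\cB$ have density at least $n^{-M}$ in a product $V_1\times\dots\times V_t$ of large sets, and let $\pi$ be a function on $\cB$ with at most $n^M$ values. Then all but a $1/n$ fraction of $\cB$ can be partitioned into \emph{cells} with the following properties. On each cell $\pi$ is constant, and so is a set of at most $(2M+1)/\alpha$ coordinates, called its \emph{kernel}. The other coordinates form a $2\alpha$-spread family of density at least $n^{-2M-1}$ in the product of their sets $V_x$.
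\end{lemma}

\begin{proof}
Suppose the uncovered part $\cF$ of some level set of $\pi$ has size at least $n^{-M-1}|\cB|$. Take a maximal $I$ for which some value of $T_I$ has probability at least $\prod_{x\in I}(n^\alpha/|V_x|)$ in $\cF$, and let the tuples with this value be a new cell. It is $2\alpha$-spread outside $I$ by maximality. Its density in $\prod_{x\notin I}V_x$ is at least $n^{\alpha|I|-2M-1}$, which also bounds $|I|$. Repeat while possible.
\end{proof}

Let $\cF$ be a family of $t$-tuples and let $R$ be a $t'$-tuple. The $t'\times t$ adjacency matrix between $R$ and $T\in\cF$ is called a \emph{pattern}. A pattern is \emph{popular} if it has probability at least $\gamma^{t'}$ in $\cF$, where $\gamma=\rho^t2^{-t-1}$. We call $R$ \emph{good} for $\cF$ if the convex hull of the popular patterns contains $[1/4,3/4]^{t'\times t}$.

\begin{lemma}\label{good}
Fix $t,t'$, and let $\cF$ be a $4\alpha$-spread family of $t$-tuples. Then all but $n^{1-c/3}$ single vertices are good for $\cF$. So are all but an $n^{-\alpha}$ fraction of the members of any $4\alpha$-spread family of $t'$-tuples.
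\end{lemma}

\begin{proof}
Call a subset of an ordered set \emph{sparse} if it contains at most a tenth of every initial segment. Fix an order on $[t]$ and a target in $\{0,1\}^t$. Call a vertex \emph{exceptional} if none of its popular patterns agrees with the target outside a sparse set. We claim that the set $Y$ of exceptional vertices has size less than $n^{1-c/2}$.

Suppose not, and go through the coordinates of $T\in\cF$ in order. Whenever $T_x$ splits what remains of $Y$, keep only the vertices with the target adjacency to $T_x$. By (R), the probability that more than $j/10$ of the first $j$ coordinates fail to split is at most $2^jn^{-j/20+4\alpha j}$. So for most $T$, at least $\rho^t|Y|$ vertices of $Y$ agree with the target outside a sparse set. Hence some vertex of $Y$ does so with probability at least $\rho^t/2$, a contradiction. The claim holds equally for subfamilies of $\cF$ of constant relative size.

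Now fix a target matrix, an order on its rows, and an order within each row. Go through the vertices of $R$ in order, each time restricting the family to a popular pattern of that vertex, chosen by a fixed rule. Unless the vertex is exceptional for the current family, use a pattern that agrees with its target row outside a sparse set. If $R$ is drawn from a $4\alpha$-spread family, the exceptional rows form a sparse set except with probability $\sum_{j\ge1}2^jn^{-cj/20+4\alpha j}=o(n^{-\alpha})$. There are only $O(1)$ choices of targets and orders, so we may assume this for all of them.

Given a real matrix $(w_{xy})$, take its signs as the target, and order rows and entries by decreasing absolute weight. The resulting popular pattern $(p_{xy})$ agrees with the target on at least $0.81$ of the total weight. Thus $\sum w_{xy}(p_{xy}-\frac12)\ge\frac14\sum|w_{xy}|$, and both assertions follow by the separation theorem.
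\end{proof}

The remaining lemmas rest on the following form of Theorem \ref{pfr}. The first step of its proof is the flattening argument of Bourgain and Gamburd \cite{BGam}.

\begin{lemma}\label{coset}
For every $q\ge2$ there is $C_q$ with the following property. Let $\mu$ be a probability measure on a finite abelian group of exponent dividing $q$. If $\|\mu^{*4^J}\|_2^2\ge e^{-r}$ and $r\ge J^2$, then some subgroup of order at most $e^{(1+C_q/J)r}$ has a coset of $\mu$-measure at least $e^{-C_qr/J^2}$.
\end{lemma}

\begin{proof}
Suppose first that a probability measure $\mu'$ satisfies $\|\mu'*\mu'\|_2^2\ge a/D$, where $a=\|\mu'\|_2^2$ and $D\ge2$. Let $S$ be the set on which $a/(100D)\le\mu'\le100Da$. By Young's inequality, restricting $\mu'$ to $S$ changes $\mu'*\mu'$ by at most $\frac14\sqrt{a/D}$ in $\ell_2$. So $S$ has size at most $100D/a$ and additive energy at least $D^{-O(1)}a^{-3}$. By the Balog--Szemer\'edi--Gowers theorem (see \cite{TV}), it has a subset of size at least $D^{-O(1)}/a$ with doubling $D^{O(1)}$. Theorem \ref{pfr} then gives a subgroup of order at most $D^{O(1)}/a$ with a coset of $\mu'$-measure at least $D^{-O(1)}$.

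The numbers $-\log\|\mu^{*2^j}\|_2^2$ are nondecreasing in $j$, and lie in $[0,r]$ for $j\le2J$. So the above applies to $\mu'=\mu^{*2^j}$ for some $J\le j<2J$, with $D=e^{r/J}$. We get a subgroup $H$ of order at most $e^{r+O(r/J)}$ such that the image $\bar\mu$ of $\mu$ modulo $H$ satisfies $\|\bar\mu^{*2^J}\|_2^2\ge e^{-O(r/J)}$. Repeat the argument for $\bar\mu$, with some $0\le j<J$ and $D=e^{O(r/J^2)}$. This gives a subgroup of the quotient, of order $e^{O(r/J)}$, with a coset of $\bar\mu^{*2^j}$-measure $e^{-O(r/J^2)}$. By averaging, some coset has at least this $\bar\mu$-measure.
\end{proof}

\begin{lemma}\label{flat}
For all $M,\theta>0$ there is $s$ with the following property. If $\psi$ maps a set $Y$ into an $\mathbb F_2$-space of order at most $n^M$, then there is $P\subseteq Y$ with $|P|\ge n^{-\theta}|Y|$ such that the sum of $\psi$ over $s$ independent random elements of $P$ takes each value with probability at most $n^\theta/|H|$. Here $H$ is the group generated by $\psi(P)-\psi(P)$.
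\end{lemma}

\begin{proof}
Choose a coset of a subgroup $H$ whose preimage $P$ maximises $|P||H|^{-\theta/M}$. Then $|P|\ge n^{-\theta}|Y|$, and the differences generate $H$. Moreover, the law $\mu$ of $\psi$ on $P$ gives measure at most $i^{-\theta/M}$ to any coset of a subgroup of index $i$ in $H$. If $\|\mu^{*4^J}\|_2^2>n^\theta/|H|$ for a large constant $J$, then Lemma \ref{coset} gives such a coset with $i\ge n^{\theta/2}$ and measure $n^{-O(M/J^2)}$, a contradiction. So $s=2\cdot4^J$ works.
\end{proof}

An \emph{$M$-model modulo $q$} for a pair of vertex sets $(Y,Y')$ is a matrix $L:Y\times Y'\to\mathbb Z_q$ whose rows generate a group of order at most $n^M$. Its columns generate a group of the same order. An \emph{error} is a pair at which $L\ne A$, and the \emph{noise} is the probability of an error.

The next lemma is a noise-tolerant form of approximate duality \cite{BLR,BDL}. Its proof combines Bourgain's amplification by sums \cite{Bo} with a rank reduction in the style of Nisan and Wigderson \cite{NW}.

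\begin{lemma}\label{bias}
Fix $q\ge2$ and $M,\delta>0$. Let $\mu,\mu'$ be probability measures on $V$ with atoms at most $n^{c/2-1}$. Suppose their supports have an $M$-model modulo $q$ with noise at most $n^{-\delta}$ under $\mu\times\mu'$. Then $q=2$, and the edge density under $\mu\times\mu'$ is $1/2+o(1)$.
\end{lemma}

\begin{proof}
Put $z=e^{2\pi i/q}$. For $q\ge3$ we always have $|\ex z^A|\ge1/2$. So it suffices to derive a contradiction from $\ex\,\mathrm{Re}(\lambda z^A)\ge\eps$, where $|\lambda|=1$ and $\eps>0$ is fixed.

Pass to the subrectangle that maximises the integral of $\mathrm{Re}(\lambda z^A)-\eps/2-n^{\delta/2}1_{L\ne A}$. Both of its sides have measure at least $\eps/4$. Every one of its rows and columns has mean $\mathrm{Re}(\lambda z^A)$ at least $\eps/2$ and noise at most $n^{-\delta/2}$. Hence we may now restrict \emph{one} side arbitrarily, at the cost of halving $\eps$ and $\delta$.

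Let $H$ be the row group of this subrectangle, and regard the columns as characters of $H$. Two applications of H\"older's inequality and Parseval's identity give, for every $s$,
\[
(\eps/4)^{4s^2}\le|H|\,\|\mu^{*s}\|_2^2\,\|\mu'^{*s}\|_2^2 ,
\]
where $\mu$ and $\mu'$ now denote the induced measures on $H$ and its dual. So one of the two squared norms is $\Omega(|H|^{-1/2})$. Suppose $|H|>n^{c/10}$, and take $s=4^J$ with $J$ a large constant. By Lemma \ref{coset} we can restrict that side to a part of measure $n^{-O(M/J^2)}$ so that the group has order at most $|H|^{0.7}$.

After a number of such steps depending only on $M$ and $c$, we have $|H|\le n^{c/10}$. If $J$ is large, the total loss in measure is at most a factor $n^{c/10}$. Two more steps make all rows equal and then make $L$ constant. The atoms are still at most $n^{c-1}$ and the noise is $o(1)$, which contradicts (R).
\end{proof}

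\begin{lemma}\label{residue}
For all $q\ge2$ and $M\ge1$ there is $C_{q,M}$ such that the following holds for fixed $0<\eta\le\alpha$, $\delta>0$ and $t\ge2^{C_{q,M}/\eta}$. Let $\cF$ have density at least $n^{-M\log t}$ in a product $V_1\times\dots\times V_t$ of large sets. Let $B$ be a nonempty set of vertices such that, for each $b\in B$, some residue of $d(b,T)$ modulo $q$ has probability more than $1-n^{-\delta}$ in $\cF$.

Then some $V_x$ has a subset $Y$ with $|Y|\ge n^{-\eta/2}|V_x|$ such that $(Y,B)$ has a $(C_{q,M}\log t)$-model modulo $q$ with noise at most $n^{-\delta/2}$. In particular, $|B|\le n^{1-c/2}$ if $q\ge3$.
\end{lemma}

\begin{proof}
Sample $\lfloor n^\delta/4\rfloor$ independent vertices of $B$, and let $\varphi(a)$ be the adjacency vector of $a$ on the sample, modulo $q$. With probability at least $1/2$, the sum $\sum_x\varphi(T_x)$ takes a single value on at least half of $\cF$. Also, \whp\ every combination of $O(\log n)$ adjacency rows that vanishes on the sample vanishes on all but an $n^{-\delta/2}$ fraction of $B$, since there are only $e^{O(\log^2n)}$ such combinations. Fix a sample with both properties.

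Let $\mu_x$ be the law of $\varphi$ on $V_x$, and let $J$ be maximal with $2\cdot4^J\le t$. By Fourier inversion and H\"older's inequality, some $x$ satisfies
\[
\tfrac12n^{-M\log t}\le\ex_\chi|\widehat{\mu_x}(\chi)|^t\le\|\mu_x^{*4^J}\|_2^2 .
\]
Lemma \ref{coset} gives $Y\subseteq V_x$ of relative size $n^{-O(M/J)}\ge n^{-\eta/2}$ such that $\varphi(Y)$ generates a group of order $n^{O(\log t)}$. This group is generated by the vectors of $O(\log t\log n)$ vertices. For $a\in Y$, write $\varphi(a)$ as a combination of these vectors, and let $L(a,\cdot)$ be the same combination of the adjacency rows on $B$. This is the required model. The last assertion follows from Lemma \ref{bias}.
\end{proof}

\section{The lower bound}

In this section we prove Theorem \ref{main}, apart from one lemma whose proof is deferred. The regular subgraph will have three main parts: a set $X$ of about $k$ vertices, a much smaller set $W$ made of exchangeable tuples, and a set of \emph{anchors} chosen in advance. Exchanges in $W$ make the degrees of $X$ exact and those of $W$ correct up to a constant. The anchors remove the remaining errors.

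\medskip\noindent{\bf Systems.}
Fix $M\ge1$ and $0<\eta\le\alpha/2$. Let $t_0$ be large in terms of $K$, $M$ and $\alpha$, and put $Q=4\cdot t_0!$. Let $\cQ$ consist of $4$, the odd primes up to $t_0$, and possibly also $2$. Put $t_1=\lceil2^{C_1/\eta}\rceil$, where $C_1$ is large in terms of $t_0$ and independent of $\eta$. Take $1/g\ll\omega\ll1/t_1$, and set
\[
\nu=\lfloor\omega\log n/g\rfloor,\qquad r=\lceil10^4KQ^2t_1/\omega\rceil,\qquad\delta=\alpha/(10r).
\]

A \emph{system} consists of a set $X$ of at most $2k$ vertices, divided into $g$ \emph{groups} of size at most $3k/g$, together with some tuples $T_i\in\cB_i$ called \emph{blocks}. Each $\cB_i$ is a $2\alpha$-spread family of density at least $n^{-M}$ in a product of large sets. All these large sets are disjoint from each other and from $X$. A block is either \emph{short}, with length in $[t_0/2,t_0]$, or \emph{long}, with length in $[t_1/2,t_1]$. Block $i$ is attached to a group $J(i)$, and each group has at most $\nu$ short and at most $\nu/(100t_1)$ long blocks. We write $W$ for the set of all vertices in blocks, and $W(b)$ for those in blocks attached to the group of $b\in X$. The blocks and the vertices of $X$ are the \emph{units} of the system.

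Apply Lemma \ref{cells}, by a fixed rule, to $\cB_i$ and the function
\[
\pi(T)=\Big(\big(d(b,T)\big)_{b\in X\setminus J(i)},\ \big(d(T_x,X\setminus J(i))\big)_x\Big).
\]
For blocks of length $t$ this function has at most $n^{3K\log t}$ values, so kernels have size at most $t/1000$. Let $\cC_i$ be the cell containing $T_i$, if there is one. Note that $\cC_i$ does not depend on the vertices of $J(i)$ or on the other blocks.

For a vertex set $Y$, a \emph{$Y$-class} of block $i$ is a subfamily of $\cC_i$ of relative size at least $n^{-\alpha}$ obtained by prescribing the patterns of some vertices of $Y$. We regard it as a $4\alpha$-spread family on the coordinates outside the kernel. We only use sets with $|Y|\le|W|+3k/g+O(1)$. For these there are at most $n^{\eta/10}$ classes in total, over all blocks.

A vertex $b$ in a group $J$ is \emph{bad} if some $(J\setminus\{b\})$-class $\cF$ of a block attached to $J$ has one of the following properties:
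\begin{itemize}
\item $b$ is not good for $\cF$;
\item the block is long and, for some $q\in\cQ$, a residue of $d(b,T)$ modulo $q$ has probability more than $1-n^{-\delta}$ in $\cF$.
\end{itemize}
A block $T_i$ is \emph{bad} if one of the following holds:
\begin{itemize}
\item it lies in no cell;
\item less than an $n^{-\alpha/2}$ fraction of $\cC_i$ has the same adjacencies to $J(i)$ as $T_i$;
\item some subtuple of $T_i$ is not good for some $(J(j)\cup(W\setminus T_i))$-class of another block $j$.
\end{itemize}

\begin{lemma}\label{rare}
Fix all units but one. If that unit is a random member of $\cB_i$, it is bad with probability at most $n^{-\eta/2}$. If $2\notin\cQ$, the same holds for a random vertex of a large set.
\end{lemma}

\begin{proof}
For a block, Lemmas \ref{cells} and \ref{good} bound the probability by $n^{-1}+n^{\eta/10}(n^{-\alpha/2}+2^{t_1}n^{-\alpha})$. For a vertex, Lemmas \ref{good} and \ref{residue} show that only $O(n^{1-c/3+\eta/10})$ choices are bad.
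\end{proof}

The following is our key lemma.

\begin{lemma}\label{key}
Take a system with no bad units. Discard at most $\nu/100$ vertices of $X$, and some blocks, so that each group keeps at least $\nu/2$ short and at least $\nu/(200t_1)$ long blocks. Write $X'$, $W'$ and $W'(b)$ for what remains.

Let $Z$ be the union of a bounded number of disjoint tuples $Z_1,Z_2,\dots$ of bounded length, which avoid $X$ and the sets carrying the blocks. Assume that each $Z_l$ is good for every $(J(j)\cup W\cup Z_1\cup\dots\cup Z_{l-1})$-class of every block $j$. Suppose that integers $y_v$ satisfy
\begin{itemize}
\item[(a)] $\big|y_b-d(b,W'\setminus W'(b))-|W'(b)|/2\big|\le\nu/100$ for all $b\in X'$;
\item[(b)] $\big|y_u-d(u,X')-|W'|/2\big|\le\nu/100$ for all $u\in W'\cup Z$;
\item[(c)] either $2\in\cQ$, or $y_b\equiv d(b,W')\pmod2$ for all $b\in X'$.
\end{itemize}
Then each remaining block can be replaced by a member of its cell, with targets inherited by position, so that the resulting set $W^*$ has the following properties. For $b\in X'$ we have $d(b,W^*)=y_b$. The quantity $|d(u,X'\cup W^*\cup Z)-y_u|$ is at most $C$ for $u\in W^*$, and at most $C'$ for $u\in Z$. Here the positive integer $C$ depends only on $t_1$, and $C'$ only on $t_1$ and $|Z|$.
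\end{lemma}

We prove this lemma in the next section, and now deduce the theorem from it.

\medskip\noindent{\bf Anchors.}
Each vertex of our subgraph other than an anchor will have a \emph{colour}, $0$ or $1$, and possibly a \emph{label}. These record its adjacencies to a graph on $\Gamma_0\cup\Gamma_1$, embedded beforehand by Lemma \ref{embed}. The set $\Gamma_0$ is independent and completely joined to $\Gamma_1$. The set $\Gamma_1$ spans a matching together with some isolated vertices, called \emph{switches}, each belonging to a label. A vertex of colour $i$ is joined to $\Gamma_i$ and not to $\Gamma_{1-i}$, except that a labelled vertex of colour $0$ is also joined to the switches of its label.

Suppose $S$ has $n_i$ vertices of colour $i$, and we plan to add $a_i$ vertices of $\Gamma_i$, where
\begin{equation}\label{anch}
d=n_1+a_0+1,\qquad a_0=0\ \text{ or }\ d=n_0+a_1,\qquad d(n_0+n_1+a_0+a_1)\ \text{is even}.
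\end{equation}
Suppose we can choose at most $a_1$ switches, for labels occurring exactly once in $S$, so that every vertex of $S$ will get degree $d$. By \eqref{anch}, these switches and the vertices from $\Gamma_0$ also get degree $d$. The other vertices from $\Gamma_1$ get degree $d-1$ if matching edges are ignored, so their number is even by the handshake lemma. Taking them as whole matching edges gives a $d$-regular induced subgraph.

\medskip\noindent{\bf Case 1. Some large set has no piece of low rank.}
We prove the following.

\begin{prop}\label{free}
There is $C_0$ such that, for every $0<\eta\le\alpha/2$, there is $\delta_\eta>0$ for which the following holds. Suppose $|U|\ge n^{1-\alpha/2}$, and no pair of subsets of $U$ of size at least $n^{-\eta}|U|$ has a $(C_0/\eta)$-model modulo $2$ with noise at most $n^{-\delta_\eta}$. Then $G$ has a regular induced subgraph on at least $k/2$ vertices.
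\end{prop}

\begin{proof}
We use systems with $M=1$ and $2\in\cQ$. Take constants
\[
1/m\ll1/g\ll\omega\ll\sigma\ll1/h\ll\eps\ll\zeta\ll1/\beta\ll\xi'\ll\xi\ll1/\beta_0\ll1/t_1,
\]
and put $\delta_\eta=\delta/2$. Since $\log t_1=O(1/\eta)$, we can choose $C_0$, independently of $\eta$, so that Lemma \ref{residue} with $q=2$ gives a $(C_0/\eta)$-model when applied to a class of a long block.

\medskip\noindent\emph{Anchors and a regular set.}
Let $L=\lfloor\sigma\log n\rfloor$. Embed $h$ copies of $\Gamma_1$, each with $2C$ switches for each of $L$ labels and with $CL+1$ matching edges. Every combination of a label and $h$ colours, one for each copy, is realised by at least $n^{-\eta/5}|U|$ vertices of $U$. Take equally many for each combination, and apply Theorem \ref{reg} to their union. This gives an $\eps$-regular set $V^*$, whose density $p$ lies in $[\rho/2,1-\rho/2]$ by (R).

For some copy, each colour occupies at least a third of $V^*$. Otherwise a sixth of $V^*$ would agree with one fixed colour vector in at least $0.6h$ places, contradicting Chernoff's bound. Keep only this copy. Remove the $O(\eps)$ fraction of $V^*$ whose density to either colour class is not $p\pm\eps$.

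There are $\Omega(c_\eps L)$ labels $x$ whose remaining vertices of colour $0$ form a set $V_x$ of size at least $n^{-\eta/4}|U|$. Use products of such sets as the families $\cB_i$, giving each group $\nu$ blocks of length $t_0$ and $\lfloor\nu/(100t_1)\rfloor$ of length $t_1$. Let $V^0$ and $V^1$ be the remaining vertices of each colour with unused labels. Every vertex of $V^0$, $V^1$ and the $V_x$ has density $p+O(\eps)$ to both $V^0$ and $V^1$.

Lemma \ref{rare} also holds for a random vertex of $V^0$ or $V^1$. Indeed, by Lemma \ref{residue} and our hypothesis, the modulus $2$ makes fewer than $n^{-\eta}|U|$ vertices of $U$ bad for each class, while $|V^i|\ge n^{-\eta/4}|U|$.

\medskip\noindent\emph{A random process.}
Put $k'=m\lfloor\zeta k/m\rfloor$, $d_0=\lfloor p(k+k')\rfloor$ and $a_1=2C|W|$. Choose the blocks independently at random. Let $X_0$ consist of $d_0$ random vertices of $V^1$ and $k-d_0$ of $V^0$. Its degrees are accurate only to $O(\eps k)$, which is too coarse for Lemma \ref{key}. We therefore form $X$ by adding $k'$ further vertices of $V^0$, in $m$ equal rounds. The positions of $X$ are assigned evenly to the groups in advance. Define
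\[
\hat d(v)=\begin{cases}d\big(v,(X\cup W)\setminus W(v)\big)+|W(v)|/2+a_11_{v\in V^1},&v\in X,\\ d(v,X)+|W|/2,&v\in W.\end{cases}
\]
We want $\hat d$ to be close to $d_0$.

The new vertices must not reveal too much about any one old vertex. We ensure this with the Laplace mechanism of differential privacy \cite{DMNS}. To \emph{publish} a vector means to reveal it after adding to each coordinate independent noise of density proportional to $e^{-|x|/\sqrt k}$. \emph{Whp} all noise terms used below are $o(k)$.

First publish $\hat d$ as computed with $X_0$ in place of $X$, obtaining $\tilde d$. Set $\tau_v=(d_0-\tilde d(v))/k'$ for $v\in X_0\cup W$. For every new vertex set $\tau_v=p'$, where $p'$ is defined by
\begin{equation}\label{sched}
\sum_{v\in X_0\cup W}\tau_v+p'k'=d_0 .
\end{equation}
We aim to join each $v$ to a $\tau_v$ fraction of the later vertices. \emph{Whp} $\tilde d(v)=pk+O(\eps k)$ for all $v$, and hence $|\tau_v-p|=O(\eps/\zeta^2)\le\zeta$. By regularity, with probability at least $0.9$ we also have
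\begin{equation}\label{cov}
\sum_{b,b'\in X_0}\big|\ex_{a\in V^0}(A(a,b)-p)(A(a,b')-p)\big|=O(\eps k^2).
\end{equation}

Let $Y$ be the set of vertices chosen before a round, including $W$. We maintain a vector $\lambda\in\mathbb R^Y$ with sum zero, initially $0$. At the start of the round we publish it, obtaining $\tilde\lambda$. Let $P^+$ be the $\lceil(1-p)\xi k\rceil$ positions with the largest $\tilde\lambda_b$, and $P^-$ the $\lceil p\xi k\rceil$ positions with the smallest. Let $S$ be the first $\lceil\xi'k\rceil$ other positions of $X_0$, and let $R$ be the rest of $Y$. Put $\lambda^+=\min_{P^+}\tilde\lambda$ and $\lambda^-=\max_{P^-}\tilde\lambda$. For a candidate $a\in V^0$ for a new position, write $x_b=A(a,b)$ and
\begin{align*}
H_1&=\sum_{b\in P^+}x_b+\sum_{b\in P^-}(1-x_b),\\
H_2&=\Big|\sum_{b\in R}(x_b-p)\Big|+\Big|\sum_{b\in R}\frac{\tilde\lambda_b-\lambda^-}{\lambda^+-\lambda^-}(x_b-p)\Big|,\\
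H_3&=|D-y|,\quad\text{where}\quad D=\sum_{b\in Y\setminus W(a)}x_b,\quad y=\Big\lfloor\sum_{b\in Y}\tau_b-\frac{|W(a)|}2\Big\rfloor .
\end{align*}
Let $F(a)=\exp(-\beta H_1-\beta H_2-\beta_0H_3)$. The vertices of the round are drawn independently, each with probability proportional to $F(a)+n^{-\eta/8}$. Let $\Delta$ be the sum of the vectors $x-\tau$ over the round. We add to $\lambda$ the vector $\Delta$ minus its mean, and give the new vertices $\lambda_v=0$.

\medskip\noindent\emph{Each unit remains random.}
Condition on the published vectors and on all units but one. Changing one vertex changes the probability of each later choice by a factor $e^{O(\beta)}$. It changes each vector to be published by $O(k)$ in $\ell_1$, and so changes the density of the noise by a factor $e^{O(m\sqrt k)}$. The law from which a new vertex is drawn has density at most $2n^{\eta/8}$. Since $\zeta\ll1/\beta$, the conditional law of the remaining unit has density at most $n^{\eta/4}$ with respect to the uniform one.

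Thus \whp\ all vertices are distinct and, by Lemma \ref{rare}, no unit is bad. In the same way, (R) gives the following \whp, for every round and every $b\in Y$.
\begin{itemize}
\item[($*$)] Modify $F$ by setting $x_b=0$ in its formula. Optionally, omit a final segment of the terms of $H_1$, or restrict to one value of $D$ computed with $x_b=0$. If the resulting weight has mean at least $n^{-\eta}$ on $V^0$, then $b$ splits the measure it defines.
\end{itemize}
Indeed, there are only $k^{O(1)}$ such weights, and none depends on the vertex in position $b$.

\medskip\noindent\emph{One new vertex.}
Assume \eqref{cov}, the bounds on $\tau$, and ($*$) for the current round. By Chebyshev's inequality, at least half of $V^0$ has $H_2,H_3=O(\zeta k)$. Now insert the terms of $H_1$ one at a time. By ($*$), each retains at least a $\rho e^{-2\beta_0}$ fraction of the mean weight. Hence
\[
\ex_{a\in V^0}F(a)\ge\exp\big(-O(\beta_0\xi k)-O(\beta\zeta k)\big)\ge n^{-\eta/10}.
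\]
So the term $n^{-\eta/8}$ affects probabilities by only $n^{-\Omega(1)}$. The same bound shows that $H_1+H_2\le\rho\xi'k/100$ except with probability $n^{-\Omega(1)}$. By ($*$), each term of $H_1$ equals $1$ with probability at most $e^{2\beta_0-\beta}/\rho+o(1)\le\rho/10$.

For $s>y$ and $b\in S$, ($*$) also gives
\[
\pr[D=s,\ x_b=1]\le\rho^{-1}e^{-\beta_0}\,\pr[D=s-1]+n^{-\Omega(1)} .
\]
If $D>y$ and $H_1+H_2\le\rho\xi'k/100$, then $x_b=1$ for at least $\rho|S|/4$ positions $b\in S$. Summing over $S$ gives $\pr[D=s]\le\frac12\pr[D=s-1]+n^{-\Omega(1)}$. The case $s<y$ is symmetric. So $H_3\le\sqrt k$ except with probability $O(2^{-\sqrt k})$, and in that event
\begin{equation}\label{rowsum}
\sum_{b\in Y}(x_b-\tau_b)=O(t_0\nu).
\end{equation}

Let $\Lambda=\sum_{b\in P^+\cup P^-}|\tilde\lambda_b-\lambda^-|$, so that $\Lambda\ge(\lambda^+-\lambda^-)\rho\xi k/2$. In $\ex\sum_b(\tilde\lambda_b-\lambda^-)(x_b-\tau_b)$, the positions in $P^+\cup P^-$ contribute at most $-\rho\Lambda/4$. The others contribute $O(\xi'k)(\lambda^+-\lambda^-)=O(\xi'\Lambda/\rho\xi)$. The mean $\bar\lambda$ of $\tilde\lambda$ differs from $\lambda^-$ by $O(\Lambda/\rho\xi k)$. Together with \eqref{rowsum}, this gives
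\begin{equation}\label{drift}
\ex\sum_{b\in Y}(\tilde\lambda_b-\bar\lambda)(x_b-\tau_b)\le0 .
\end{equation}

\medskip\noindent\emph{Conclusion.}
We now argue as in Blackwell's approachability theorem \cite{Bl}. While our assumptions hold, \eqref{drift} shows that each round increases $\|\lambda\|_2^2$ by at most $2k(k'/m)^2+o(k^3)$ in expectation. So with positive probability all the events above occur and finally $\|\lambda\|_2^2=O(k^3/m)$. Then at most $\nu/(1000t_1)$ vertices have $|\lambda_v|>\nu/1000$.

By \eqref{rowsum}, the means subtracted from $\Delta$ total $O(\zeta t_0\nu)$ in absolute value. Using the definition of $\tau$ for the initial vertices, and \eqref{sched} and $H_3\le\sqrt k$ for the new ones, we get
\[
\hat d(v)=d_0+\lambda_v+O(\zeta t_0\nu+k/m)+o(k).
\]
Discard the vertices of $X$ with $|\lambda_v|>\nu/1000$, and the blocks containing such a vertex. Set $a_0=0$ and $d=n_1+1$, and increase $a_1$ by one if \eqref{anch} requires it. Lemma \ref{key} applies with $Z=\emptyset$ and
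\[
y_b=d-d(b,X')-a_11_{b\in V^1},\qquad y_u=d-C .
\]
The vertices of $X'$ now have the right degree. Each vertex of $W^*$ is short by between $0$ and $2C$, which its switches supply.
\end{proof}

\noindent{\bf Case 2. Pieces of low rank are everywhere.}
From now on all models are modulo $2$. By Proposition \ref{free}, for each of the finitely many values of $\eta'$ used below we may assume the following. Every set $U$ with $|U|\ge n^{1-\alpha/2}$ contains two subsets of relative size at least $n^{-\eta'}$ that have a $(C_0/\eta')$-model with noise at most $n^{-\delta_{\eta'}}$. Call a pair \emph{linear} if it has an $O(1)$-model with noise $n^{-\Omega(1)}$. Subpairs always inherit their models by restriction.

Suppose a set belongs to boundedly many linear pairs. To \emph{clean} it, remove an $o(1)$ fraction of its vertices so that each remaining vertex has noise $n^{-\Omega(1)}$ to each partner. After cleaning, the set may be replaced by arbitrary nonempty subsets, and all its pairs stay linear. To \emph{divide} a set with parameter $\eta'$, clean it and replace it by two subsets as above. In this way we can shrink and divide sets one at a time without losing linearity.

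\medskip\noindent\emph{The first anchors.}
Dividing twice with $\eta'=\alpha/10$, and then cleaning, we obtain sets $U_0,U_1,U_2$ of size at least $n^{1-\alpha/4}$ and constants $M\ge3$ and $0<\delta_1\le\alpha/10$ with the following properties. The pair $(U_0,U_1)$ is linear with noise at most $n^{-\delta_1}$. Each $a\in U_2$ has a model row $\psi_0(a)$ on $U_0$ and $U_1$, with noise at most $n^{-\delta_1}$ on each. These rows generate a group of order at most $n^{M/3}$.

We use systems with this $M$, with $\eta=\alpha/2$, and with $2\notin\cQ$. Take $m$ even and
\[
\theta\ll1/m\ll\zeta\ll\eps\ll1/g\ll\omega\ll1/t_1 .
\]
Give each group $\nu$ blocks of length $t_0$ and $\lfloor\nu/(100t_1)\rfloor$ of length $t_1$, with $w_0$ positions in all. Embed $\Gamma_0\cup\Gamma_1$, where $|\Gamma_0|=10Cw_0$ and $\Gamma_1$ has $5Cw_0$ matching edges. Each position gets its own label with $2C$ switches. There are also two \emph{special} labels with $w_0$ switches each. We obtain sets $V^i\subseteq U_i$ of unlabelled vertices of colour $i$ for $i=0,1$, and a set $V_x\subseteq U_2$ of colour $0$ for each position $x$. All have relative size at least $n^{-\delta_1/100}$.

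\medskip\noindent\emph{Parts.}
Divide each $V^i$ repeatedly into $m$ \emph{parts}, with $\eta'=\delta_1/(100m)$. The $2m$ parts are pairwise linear. For $a$ in part $j$, let $\psi_j(a)$ be the list of its model rows on the other parts. These lists lie in a group of order $n^{O(m^2)}$, where the implied constant does not depend on $m$.

Treat the parts in turn, as follows. Clean part $j$ and apply Lemma \ref{flat} to $\psi_j$, with parameter $\theta$. This gives a set $P_j$, a group $H_j$ and an integer $s$. Divide $P_j$ into a pair $(A_j,B_j)$ with $\eta'=\theta/s$, and let $\psi_j'(a)$ be the model row of $a\in B_j$ on $A_j$. Clean $B_j$, and shrink it by applying Lemma \ref{flat} to $(\psi_j,\psi'_j)$ with parameter $\theta/s$. This gives a group $H_j'$ and an integer $s'$.

The set $B_j$ has relative size at least $n^{-3\theta/s}$ in $P_j$. Sums of $s$ values of $\psi_j$ on $B_j$ lie in one coset of the first projection of $H_j'$. Hence this projection has index at most $n^{4\theta}$ in $H_j$. Choose a linear map $\Phi_j:H_j\to\mathbb F_2^{A_j}$ such that $(h,\Phi_jh)\in H'_j$ for all $h$ in the projection. Fix $a^*\in A_j$, and for $a,b\in A_j$ put
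\[
h(a)=\psi_j(a)+\psi_j(a^*),\qquad v_j(a)=\big(h(a),\Phi_jh(a)\big),\qquad\phi_j(b,a)=\big(\Phi_jh(a)\big)(b).
\]
The matrix $\phi_j$ has rank $O(m^2\log n)$. The group $\tilde H_j$ generated by $H_j'$ and the vectors $v_j(a)$ has order at most $n^{4\theta}|H_j'|$.

\medskip\noindent\emph{The remaining anchors.}
We will cancel the parity effect of a subset of $A_j$ by two tuples from $B_j$, which also need labels. Let $\ell\ge2s'$ be a sufficiently large constant. Introduce $2\ell$ new labels for each part, each with $2C'$ switches in $\Gamma_1$, where $C'$ is valid for all $|Z|\le4m\ell$. For a part of colour $1$, such a switch is \emph{not} joined to the vertex with its label, and is joined to both specially labelled vertices. It thus has the same degree as any other switch, and it lowers the degree of its own vertex by one.

For each special label and each set $I$ of parts, we also take one \emph{special vertex} with that label and colour $0$. It is joined to $A_j$ for $j\in I$. It has no neighbours in the other sets $A_j$, in the sets $B_j$ and $V_x$, or among the special vertices.

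These are only boundedly many new vertices. Lemma \ref{embed} provides them, with the required adjacencies to the first anchors, at the cost of shrinking the sets $A_j$ and $V_x$ by constant factors. It also gives a subset $B_{j,x}\subseteq B_j$ of constant relative size for each new label $x$.

\medskip\noindent\emph{The families.}
For each block apply Lemma \ref{cells} to the product of its sets $V_x$, with $\pi=\sum_x\psi_0(T_x)$. Choose any cell, drop its kernel coordinates, and call the result $\cB_i$. The sum of $\psi_0$ is still constant on $\cB_i$. Let $w$ be the number of positions that remain.

Clean and shrink each $A_j$ in turn so that each of these sums, viewed as a function on $A_j$, is constant. Each $A_j$ still has relative size at least $n^{-\delta_1/10}$ in $U_0$ or $U_1$, so every vertex of $U_2$ has noise $n^{-\Omega(1)}$ to it. Then clean the sets $B_{j,x}$.

Arrange the labels of part $j$ into two lists of length $\ell$. For each list apply Lemma \ref{cells} to the product of the sets $B_{j,x}$, with $\pi$ the sum of $(\psi_j,\psi_j')$. Keep the cells with the most common set of kernel coordinates, and drop those coordinates. At least $\ell/2\ge s'$ coordinates remain. For a random tuple from the product, their sum takes each value with probability $O(n^\theta/|H_j'|)$, and the cells we kept cover a constant fraction of the product.

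So the two lists give sets $\Sigma^1$ and $\Sigma^2$ of sums, each of density at least $n^{-2\theta}$ in a coset of $H_j'$, and every such sum is realised by a $2\alpha$-spread family. Fix one family for each sum. By averaging there is $u_j$ such that
\[
\Sigma_j=\Sigma^1\cap(\Sigma^2+u_j)\quad\text{satisfies}\quad|\Sigma_j|\ge n^{-4\theta}|H_j'|\ge n^{-8\theta}|\tilde H_j| .
\]
Thus each $\sigma\in\Sigma_j$ has two families, with sums $\sigma$ and $\sigma+u_j$. Each $u_j$ defines a function on every $A_i$, through its second component if $i=j$ and through its first otherwise. Shrink each $A_i$ by a constant factor so that all these functions, and also $\phi_i(a,a)$, are constant on it.

\medskip\noindent\emph{Sampling.}
Let $k_0=\lfloor k/2m\rfloor$. Put $k_j=k_0$ for parts of colour $0$, and $k_j=k_0+\lfloor w/m\rfloor$ for parts of colour $1$. Call a subset of $A_j$ \emph{uniform} if both $A$ and $\phi_j$ are constant on its ordered pairs of distinct vertices.

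We claim that any $n^\zeta$ vertices of $A_j$ contain a uniform $k_j$-set. Give all pairs with $\phi_j(a,b)\ne\phi_j(b,a)$ one colour, and colour the other pairs by the values of $A$ and $\phi_j$. On a clique of the first colour, $\phi_j+\phi_j^{T}$ is the all-ones matrix minus the identity, so the clique has size $O(m^2\log n)$. The multinomial bound for Ramsey numbers shows that $(O(m^3))^{4k_j}\le n^\zeta$ vertices suffice.

Take a random subset of $A_j$ of size $\lceil n^{2\zeta}\rceil$. Cover all but $n^\zeta$ of it by disjoint uniform $k_j$-sets, and let $I_j$ be a random one of these, in random order. Each vertex of $I_j$ has density at most $2$ with respect to the uniform measure on $A_j$, and the whole tuple has density at most $(2n^{2\zeta})^{k_j}$. Choose the sets $I_j$ and the blocks independently, and divide $X=\bigcup I_j$ evenly into groups by position.

Let $\mu$ be the uniform measure on $A_i$ for some $i\ne j$, or a one-coordinate marginal of one of our families. We claim that for $a$ drawn from $\mu$, independently of $I_j$,
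\begin{equation}\label{half}
\pr[a\text{ has an error in }I_j]=n^{-\Omega(1)},\qquad\text{and \whp}\quad d(a,I_j)=(1/2+o(1))k_j .
\end{equation}
The first statement holds because the noise is $n^{-\Omega(1)}$. For the second, we may ignore the $n^{-\Omega(1)}$ fraction of $b\in A_j$ whose noise under $\mu$ is not $n^{-\Omega(1)}$. By Lemma \ref{bias}, all but $O(n^{1-c/2})$ of the others have $\mu(N(b))=1/2+o(1)$. Apply that lemma again to $\mu$ conditioned on $N(b)$. It shows that for each such $b$, all but $O(n^{1-c/2})$ of them, say $b'$, have $\mu(N(b)\cap N(b'))=1/4+o(1)$. Since $\zeta$ is small, \whp\ the random subset of $A_j$ contains none of these exceptional vertices or pairs. Chebyshev's inequality now gives \eqref{half}.

By \eqref{half} and the inequalities of Markov and Hoeffding, the following hold \whp.
\begin{itemize}
\item There are no errors between different sets $I_j$, or between $W$ and $X$.
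\item All but $o(k)$ vertices of $X\cup W$ are \emph{typical}, meaning that they have $(1/2+o(1))k_j$ neighbours in each $I_j$ not containing them.
\item Each $b\in X$ has $d(b,W\setminus W(b))=|W\setminus W(b)|/2+o(k)$.
\item At least half of the elements of each $\Sigma_j$ are \emph{usable}, meaning that in both of their families at least half of the tuples consist of typical vertices with no errors in $X$.
\end{itemize}

Now delete bad units one at a time, recomputing the cells after each deletion, until none is left. Consider a fixed sequence of $i$ units. If all units were independent and uniform, we could expose these last and in reverse order. By Lemma \ref{rare}, they would be deleted in the given order with probability at most $n^{-\eta i/2}$. So the probability of at least $i=\lceil\eps k\rceil$ deletions is at most
\[
(3k)^i(2n^{2\zeta})^{2k}n^{-\eta i/2}=o(1).
\]
Fix an outcome with all these properties. From the resulting system, which has no bad units, discard the units containing an atypical vertex. Let $I_j^+$ be what remains of $I_j$.

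\medskip\noindent\emph{Parity.}
For each subset $I\subseteq I_j^+$ of even size, translate the usable part of $\Sigma_j$ by $\sum_{a\in I}v_j(a)$. All translates lie in one coset of $\tilde H_j$, so some point belongs to at least an $n^{-9\theta}$ fraction of them. Since $\theta\ll1/m$, Theorem \ref{kleit} and Chernoff's bound show that two of the corresponding subsets differ in all but at most $\eps k/m$ elements of $I_j^+$. Their symmetric difference $I_j'$ has even size, and
\[
\sum_{a\in I_j'}v_j(a)=\sigma+\sigma'
\]
for some usable $\sigma$ and $\sigma'$. Put $X'=\bigcup I_j'$.

For each $j$, choose one tuple from the first family of $\sigma$ and one from the second family of $\sigma'$. By Lemma \ref{good} we can choose these tuples in turn so that they are typical, have no errors in $X$, and are good as required in Lemma \ref{key}. Let $Z$ be their union.

The two tuples of part $j$ have total $(\psi_j,\psi_j')$-sum $u_j+\sum_{a\in I'_j}v_j(a)$. So for $b\in I_i'$ with $i\ne j$, these tuples and $I_j'$ together contribute $u_j(b)$ to the degree of $b$ modulo $2$. For $b\in I_j'$ they contribute $u_j(b)+\sum_{a\in I_j'}(\phi_j(b,a)+A(b,a))$. Neither expression depends on $b$ within its part. The same is true of the contribution of each block. Hence
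\begin{equation}\label{par}
d(b,X'\cup W'\cup Z)\bmod2\quad\text{is constant on each }I_j' .
\end{equation}

\medskip\noindent\emph{Conclusion.}
Let $n_i$ count the vertices of colour $i$ in $X'\cup W'\cup Z$, together with two special vertices $z_1,z_2$ yet to be chosen, one with each special label. Take $a_1\in\{5Cw_0,5Cw_0+1\}$ so that $d=n_0+a_1$ is even, and put $a_0=d-n_1-1$. Then \eqref{anch} holds. For a vertex $v$ of colour $i$, write $a(v)=a_i$. Define
\[
y_b=d-a(b)-d(b,X'\cup Z\cup\{z_1,z_2\})\qquad(b\in X').
\]
Every subset of $[m]$ is the symmetric difference of two sets whose sizes lie in $\{m/2,m/2+1\}$. So by \eqref{par} we can choose $z_1$ and $z_2$, each joined to $m/2$ or $m/2+1$ parts of each colour, so that condition (c) of Lemma \ref{key} holds. Put $y_u=d-a_0-C$ for $u\in W'$. For $u\in Z$ put $y_u=d-a_0-C'$ if $u$ has colour $0$, and $y_u=d-a_1+C'$ if it has colour $1$.

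Up to errors $O(t_1\eps k)$, which are much smaller than $\nu$, we have
\[
d-a_0=d-a_1=mk_0+w,\qquad d(v,X')=mk_0+w/2
\]
for every $v\in X'\cup W'\cup Z\cup\{z_1,z_2\}$. This gives (a) and (b), so Lemma \ref{key} applies. The vertices of $X'$ now have the right degree, and those of $W^*\cup Z$ are corrected by their switches. Each of $z_1$ and $z_2$ is then short by $w/2+O(t_1\eps k)$, which its own switches supply. We have used at most $(2C+2)w_0+O(1)\le a_1$ switches. We therefore obtain a $d$-regular induced subgraph on more than $k/2$ vertices, and Theorem \ref{main} follows.\qed

\section{Proof of key lemma}

We use the following standard rounding fact (compare \cite{BG}).

\begin{lemma}\label{round}
Let $O_1,\dots,O_\ell$ be finite sets of options, each option having a cost and a vector in $[0,t]^{t'}$. Given a probability distribution on each $O_j$, one can choose an option from each so that the total cost is at most its expectation, and each coordinate of the total vector is within $tt'$ of its expectation.
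\end{lemma}

\begin{proof}
Minimise the expected cost over all distributions with the same expected total vector. At an optimal vertex of this polytope, at most $t'$ of the distributions are not concentrated on a single option. Replace each of these by the cheapest option in its support.
\end{proof}

\noindent{\bf Proof of Lemma \ref{key}.}
For each remaining block we maintain a subfamily of its cell. At the start, it consists of the tuples having the same adjacencies to $J(i)$ as $T_i$, and it has relative size at least $n^{-\alpha/2}$. We correct first $X'$, then the kernels and $Z$, and finally the other vertices of the blocks.

\medskip\noindent\emph{The vertices of $X'$.}
Treat the vertices $b\in X'$ in turn. Let $J$ be the group of $b$. For each block attached to $J$, forget the prescribed pattern of $b$. This gives a $(J\setminus\{b\})$-class containing the current family, and we prescribe the pattern of $b$ in it afresh. By the definition of the cells, the degree of no other vertex of $X$ is affected.

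Since $b$ is not bad, each short block has a popular \emph{low} pattern, in which $b$ is joined to at most $0.26$ of the block. It also has a popular \emph{high} pattern, in which $b$ is joined to at least $0.74$ of it. Reserve $6Q^2t_1$ short blocks with the same difference between high and low. This difference is at most $t_0$, so it divides $Q$. Make half of the reserved blocks low and half high. The long blocks attached to $J$ have at most $\nu/100$ vertices in total. So by (a), the other short blocks can be made low or high in such a way that the deficit $y_b-d(b,W')$ is at most $t_0$ in absolute value.

Suppose $2\notin\cQ$ and the deficit is odd. By (c), some short block has changed the parity of its contribution. Give that block its old pattern back, which makes the deficit even.

For each $q\in\cQ$, each long block has a pattern of probability at least $2^{-t_1}n^{-\delta}$ that changes its contribution by an amount not divisible by $q$. Among the long blocks that have so far been changed fewer than $r$ times, choose for each $q$ a separate set of $Q$ blocks for which these amounts are congruent modulo $Q$. The amounts generate a subgroup of $\mathbb Z_Q$ whose index is divisible by no $q\in\cQ$. This index is therefore $1$ or $2$, and it is $1$ if $2\in\cQ$. So by changing at most $Q^2$ long blocks we can make the deficit a multiple of $Q$. It is then at most $2Q^2t_1$ in absolute value, and we remove it by changing reserved blocks from low to high or from high to low.

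There are always enough long blocks, since at most $3kQ^2/(gr)\le\nu/(400t_1)$ of those attached to $J$ are changed $r$ times. The family of a short block loses at most a constant factor for each $b\in J$. That of a long block loses at most a factor $(2^{t_1}n^\delta)^r$ in all. So every family keeps relative size at least $n^{-0.7\alpha}$. From now on, every choice of tuples from the families gives $d(b,W^*)=y_b$ for all $b\in X'$.

\medskip\noindent\emph{The kernels and $Z$.}
Let $w=|W'|$. Call the positions outside the kernels \emph{free}, and let $N\ge0.999w$ be their number. Treat the kernels in turn, and then $Z_1,Z_2,\dots$. Let $R$ be the current tuple. By (b), each vertex of $R$ needs $N/2\pm N/100$ neighbours among the free positions.

By assumption, $R$ is good for the current family of every block other than its own. We can therefore choose distributions on the popular patterns that give each vertex of $R$ the required degree in expectation, up to $t_1$. By Lemma \ref{round}, we can choose actual popular patterns with error at most $(|R|+1)t_1$. Restrict the families to these patterns. There are at most $w+O(1)$ restrictions, each by a constant factor. Since $\omega$ is small, the families keep relative size at least $n^{-\alpha}$, and so they remain classes of the required kind.

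\medskip\noindent\emph{The free positions.}
Restrict each family further, by a factor $k^{O(1)}$, so that each free position has a fixed degree into the union of $X'$, $Z$ and the kernels. By the definition of the cells, its degree into $X'$ differs from that of the original vertex by at most $3k/g+\nu/100\le w/1000$. So by (b), each free position $u$ needs $N/2+x_u$ neighbours among the free positions, where $|x_u|\le N/100$. Let $\bar x$ be the mean of the $x_u$, and put
\[
P_{uv}=\frac12+\frac{x_u+x_v-\bar x}N .
\]
Then $\sum_vP_{uv}=N/2+x_u$ and $|P_{uv}-1/2|\le0.03$.

We now choose the blocks one at a time. When a block is chosen, we restrict each later family to one popular pattern with it. The families keep relative size at least $n^{-2\alpha}$, so they are $4\alpha$-spread. By Lemma \ref{good} we can therefore always choose a tuple that is good for all later families.

For a free position $v$ not yet chosen, let $e_v=\sum_u(A(u,v)-P_{uv})$, summed over the free positions $u$ already chosen. This is determined by the patterns. Let $\mathbf e_j$ be the vector of these errors on block $j$. Let $L$ be large in terms of $t_1$. While the number $\ell$ of unchosen blocks is at least $L^4$, we maintain
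\begin{equation}\label{inv}
\max_j\|\mathbf e_j\|_2\le L,\qquad\sum_j\|\mathbf e_j\|_2^2\le L^{3/2}\ell,\qquad\Big|\sum_ve_v\Big|\le L .
\end{equation}
In the rest of the proof, implied constants depend only on $t_1$.

Suppose the next block has $t'$ free positions, and write $\Delta_{uv}=A(u,v)-P_{uv}$ for $u$ in this block and $v$ in a later one. By goodness, for each later block, any matrix with entries in $[-1/5,1/5]$ is the mean of $\Delta$ under some distribution on the popular patterns.

Call a later block \emph{heavy} if $\|\mathbf e_j\|_2>L/2$, and \emph{light} otherwise. There are $O(L^{-1/2}\ell)$ heavy blocks. For each of them choose a pattern with $\sum_{u,v}e_v\Delta_{uv}\le-\|\mathbf e_j\|_2/5$. This multiplies $\|\mathbf e_j\|_2^2$ by at most $1-1/(10L)$.

Let $\sigma=O(L)$ be the sum of $e_v$ over all later blocks. The sum over the light blocks is then $O(L^{1/2}\ell)$. For the light blocks take distributions with
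\[
\ex\Delta_{uv}=\kappa_u-\frac{e_v}{10Lt'} .
\]
Here $\kappa_u$ is chosen so that $\sum_v\Delta_{uv}$, taken over all later blocks, has mean $-\sigma/t'$. This gives $\kappa_u=O(L^{-1/2})$, so these distributions exist. The cross term between $\sum_u\kappa_u$ and the sum of the light errors is $O(\ell)$, and so is the total variance. The expected new value of $\sum_j\|\mathbf e_j\|_2^2$ is therefore at most
\[
\Big(1-\frac1{10L}\Big)L^{3/2}\ell+O(\ell)\le L^{3/2}(\ell-1).
\]
By Lemma \ref{round} we can choose patterns that achieve this bound and have $\sum_v\Delta_{uv}=-\sigma/t'+O(1)$ for every $u$. The new sum of errors is $O(1)$, and each light block has $\|\mathbf e_j\|_2\le L/2+O(1)$. Thus \eqref{inv} is maintained. The final error at each position of the block just chosen is $O(L)$.

When at most $L^4$ blocks remain, choose them arbitrarily from their families. Their errors are $O(L^4)$. All errors in $W^*$ are thus bounded in terms of $t_1$ alone, as required.\qed

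\section{Concluding remarks}

The proof passes through a long hierarchy of constants, and we have not tried to extract a rate at which $f(n)/\log n$ grows. A wide gap remains between Theorem \ref{main} and the bound $f(n)=O(\sqrt n)$ of \cite{DM}. The natural next question is whether $f(n)\ge n^c$ for some $c>0$. Our method is far from this, since the anchors and the exchanged tuples together contain only a small multiple of $\log n$ vertices.

The prime $2$ is special for a simple reason. A variable with values in $\{0,1\}$ is biased modulo every $q\ge3$, and by Lemma \ref{bias} this rules out large pieces of low rank modulo $q$. Modulo $2$ such pieces can exist, but only at density $1/2+o(1)$. In Case 2 this fact also supplies the approximate regularity that has to be built by hand in Case 1.

\begin{thebibliography}{99}

\bibitem{AKS} N. Alon, M. Krivelevich and B. Sudakov, Large nearly regular induced subgraphs, \emph{SIAM J. Discrete Math.} 22 (2008), 1325--1337.

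\bibitem{BG} I. B\'ar\'any and V. S. Grinberg, On some combinatorial questions in finite-dimensional spaces, \emph{Linear Algebra Appl.} 41 (1981), 1--9.

\bibitem{BLR} E. Ben-Sasson, S. Lovett and N. Ron-Zewi, An additive combinatorics approach to the log-rank conjecture in communication complexity, arXiv:1111.5884.

\bibitem{BDL} A. Bhowmick, Z. Dvir and S. Lovett, New bounds for matching vector families, \emph{SIAM J. Comput.} 43 (2014), 1654--1683.

\bibitem{Bl} D. Blackwell, An analog of the minimax theorem for vector payoffs, \emph{Pacific J. Math.} 6 (1956), 1--8.

\bibitem{Bo} J. Bourgain, More on the sum-product phenomenon in prime fields and its applications, \emph{Int. J. Number Theory} 1 (2005), 1--32.

\bibitem{BGam} J. Bourgain and A. Gamburd, Uniform expansion bounds for Cayley graphs of $SL_2(\mathbb F_p)$, \emph{Ann. of Math.} 167 (2008), 625--642.

\bibitem{CGMS} M. Campos, S. Griffiths, R. Morris and J. Sahasrabudhe, An exponential improvement for diagonal Ramsey, arXiv:2303.09521.

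\bibitem{CG} F. Chung and R. Graham, \emph{Erd\H{o}s on Graphs: His Legacy of Unsolved Problems}, A K Peters, 1998.

\bibitem{CF} D. Conlon and J. Fox, Bounds for graph regularity and removal lemmas, \emph{Geom. Funct. Anal.} 22 (2012), 1191--1256.

\bibitem{DMNS} C. Dwork, F. McSherry, K. Nissim and A. Smith, Calibrating noise to sensitivity in private data analysis, in \emph{Theory of Cryptography}, Springer, 2006, 265--284.

\bibitem{DM} P. W. Dyson and B. D. McKay, Ramsey numbers for regular induced subgraphs, arXiv:2604.08215.

\bibitem{Er} P. Erd\H{o}s, Some of my favourite problems in number theory, combinatorics, and geometry, \emph{Resenhas} 2 (1995), 165--186.

\bibitem{GPW} M. G\"o\"os, T. Pitassi and T. Watson, Query-to-communication lifting for BPP, arXiv:1703.07666.

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, Marton's conjecture in abelian groups with bounded torsion, arXiv:2404.02244.

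\bibitem{Kl} D. J. Kleitman, On a combinatorial conjecture of Erd\H{o}s, \emph{J. Combin. Theory} 1 (1966), 209--214.

\bibitem{KSW} M. Krivelevich, B. Sudakov and N. Wormald, Regular induced subgraphs of a random graph, \emph{Random Structures Algorithms} 38 (2011), 235--250.

\bibitem{KSSS} M. Kwan, A. Sah, L. Sauermann and M. Sawhney, Anticoncentration in Ramsey graphs and a proof of the Erd\H{o}s--McKay conjecture, \emph{Forum Math. Pi} 11 (2023), e21.

\bibitem{NW} N. Nisan and A. Wigderson, On rank vs.\ communication complexity, \emph{Combinatorica} 15 (1995), 557--565.

\bibitem{PR} H. J. Pr\"omel and V. R\"odl, Non-Ramsey graphs are $c\log n$-universal, \emph{J. Combin. Theory Ser. A} 88 (1999), 379--384.

\bibitem{RHQ} A. F. Ramos, D. B. Hulak and R. J. G. B. de Queiroz, Pair-trace absorption certificates for regular induced subgraphs, arXiv:2604.23882.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

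\end{thebibliography}

\end{document}
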